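\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\px}{\partial_x}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\bv}[1]{\left\|#1\right\|_{BV}}

\begin{document}

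\title[Uniform controllability for $n\times n$ systems]{Uniform boundary controllability for $n\times n$ hyperbolic systems of conservation laws in the vanishing viscosity limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hyperbolic systems of conservation laws, vanishing viscosity, uniform controllability, BV stabilization, weighted Glimm functional.}
\subjclass[2020]{35L65, 35B25, 93B05, 93D15.}

\begin{abstract}
We consider a strictly hyperbolic $n\times n$ system with viscosity $\eps$ on a bounded interval, near a constant state at which no characteristic speed vanishes. We show that small BV data can be driven exactly to this state in a time of order $\log(1/\eps)$, with boundary controls and BV norms bounded independently of $\eps$. Genuine nonlinearity is not required. The control time can be taken independent of $\eps$ for triangular systems, for Temple systems, and when all speeds have the same sign, but not in general. The proof adapts the exponentially weighted Glimm functionals of Coron et al.\ (2017) and Coclite et al.\ (2024) to the viscous waves of Bianchini and Bressan.
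\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Our goal is to steer a viscous hyperbolic system to a constant state by acting at the endpoints of an interval, with controls that stay bounded as the viscosity tends to zero.

Let $I\coloneqq(0,1)$, let $\Omega\subset\R^n$ be open, and let $A\colon\Omega\to\R^{n\times n}$ be smooth. For $\eps>0$, we study
\begin{equation}
\label{eq:viscous}
\pt u+A(u)\,\px u=\eps\,\px^2u,\qquad t>0,\ x\in I.
\end{equation}
When $A=Df$, this is the viscous approximation of the system of conservation laws $\pt u+\px f(u)=0$. The target is a constant state $\bar u\in\Omega$ satisfying the following hypothesis:
\begin{equation}
\label{ass:H}\tag{H}
\text{$A(\bar u)$ has $n$ distinct real eigenvalues, and none of them is zero.}
\end{equation}
The initial and boundary conditions are
\begin{equation}
\label{eq:data}
u(0,x)=u_0(x),\qquad u(t,0)=g_0(t),\qquad u(t,1)=g_1(t),
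\end{equation}
where $u_0$ is close to $\bar u$ in BV and the functions $g_0,g_1$ are the controls.

For fixed $\eps$, parabolic theory gives local exact controllability, but only in a neighborhood of $\bar u$ of size $e^{-C/\eps}$. The problem of \emph{uniform controllability} asks whether the neighborhood and the size of the controls can be made independent of $\eps$, and in what time. It was introduced by Coron and Guerrero \cite{CG} for a linear transport-diffusion equation. Glass and Guerrero \cite{GG} proved uniform controllability in a fixed time for the Burgers equation, and L\'eautaud \cite{Lea} did so for general scalar conservation laws. These nonlinear results use the comparison principle, which systems do not have. To our knowledge, the problem has remained open for general systems.

The main result of this paper is that, under \eqref{ass:H} alone, every datum in a fixed BV neighborhood of $\bar u$ can be driven exactly to $\bar u$ in time $C\log(1/\eps)$. The BV norm of the solution, and hence the size of the controls, is bounded uniformly in $\eps$. The time can be taken independent of $\eps$ for a class that includes the triangular and the Temple systems. For an open class of $2\times2$ systems it cannot: among solutions that stay small in BV, the minimal time tends to infinity as $\eps\to0$. We deduce this last fact from an inviscid counterexample of Bressan and Coclite \cite{BC}. We do not determine the exact rate of divergence.

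The central tool comes from the feedback stabilization of entropy solutions. Coron, Ervedoza, Ghoshal, Glass, and Perrollaz \cite{CEGGP} multiplied the strength of each front in the Glimm functional by an exponential of its position, so that transport alone makes the functional decrease. Coclite, De Nitti, Garavello, and Marcellini \cite{CDGM} treated speeds of both signs, for the $p$-system on a network, by giving the two families the opposite weights $e^{\pm\gamma x}$. We put weights of this kind on the viscous waves of Bianchini and Bressan \cite{BB}, with two changes. The weights saturate at $1$, so that waves created anywhere on the line are never amplified. Moreover, the exponent depends on the size $\delta$ of the solution: $\gamma=\log(1/\delta)$. The outcome is a superlinear estimate over a fixed time, uniform in $\eps$. Iterating it, we enter the neighborhood of size $e^{-C/\eps}$ after $O(\log(1/\eps))$ steps. Exponential decay at a fixed rate would need a time of order $1/\eps$.

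The idea of repeatedly letting the waves leave the interval is due to Bressan and Coclite \cite{BC}. They used it to stabilize inviscid systems with genuinely nonlinear or linearly degenerate fields at a doubly exponential rate. Our estimate extends that rate to viscous systems and removes the assumption on the fields. Dissipating first and applying a parabolic control afterwards is the scheme of \cite{CG,GG}, and our last step is a time splitting in the manner of \cite{LR,LTT}.

Further results on uniform controllability, for linear scalar equations, are in \cite{GlassJFA,Lah,LL}. For inviscid systems, exact controllability is known for classical solutions \cite{LiRao}. For entropy solutions, we refer to \cite{AC} for Temple systems, to \cite{Glass07,Glass14} for the Euler equations, and to \cite{LiYu} for linearly degenerate systems. The stabilization of scalar laws coupled through the boundary is studied in \cite{BCH}.

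Section~\ref{sec:prelim} recalls the estimates of \cite{BB} and defines the solutions we work with. The results are stated in Section~\ref{sec:main}. The positive ones are proved in Section~\ref{sec:proof}, and the negative one in Section~\ref{sec:negative}.

\section{Basic definitions}
\label{sec:prelim}

Here we fix the notation, state what we use about the Cauchy problem on the line, and introduce the controlled solutions and the feedback law.

\subsection{Quantities of interest for the viscous system}
\label{ssec:quantities}

An affine change of the unknown preserves the form of \eqref{eq:viscous}. We therefore assume that
\[
\bar u=0,\qquad A(0)=\Lambda\coloneqq\operatorname{diag}(\lambda_1,\dots,\lambda_n),
\]
and we set
\[
c\coloneqq\tfrac14\min_i|\lambda_i|>0,\qquad \lambda^*\coloneqq\max_i|\lambda_i|,\qquad \bv{u}\coloneqq\norm{u}_{L^\infty(I)}+\TV(u;I).
\]
The canonical basis of $\R^n$ is $e_1,\dots,e_n$. The letter $C$ denotes positive constants that depend only on $A$ near $0$. They never depend on $\eps$ or on the data.

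Consider the Cauchy problem
\begin{equation}
\label{eq:cauchy}
\pt w+A(w)\,\px w=\eps\,\px^2w\quad\text{on }(0,\infty)\times\R,\qquad w(0,\cdot)=w_0.
\end{equation}

\begin{theorem}[Bianchini--Bressan \cite{BB}]
\label{th:BB}
There exist $\delta_1,c_1,C>0$ with the following property. Let $\eps>0$ and $0<\delta\le\delta_1$, and suppose that $w_0(-\infty)=0$ and $\TV(w_0;\R)\le\delta$. Then \eqref{eq:cauchy} has a unique global solution $w(t)=S^\eps_tw_0$. It is continuous in time with values in $L^1_{\rm loc}$ and smooth for $t>0$, and the following statements hold.
\begin{enumerate}[\upshape(a)]
\item For every $t>0$,
\begin{equation}
\label{eq:BB-bounds}
\norm{w(t)}_{L^\infty}+\norm{\px w(t)}_{L^1}\le C\delta,\qquad
\norm{\px w(t)}_{L^\infty}\le\norm{\px^2w(t)}_{L^1}\le C\Big(\frac{\delta}{\sqrt{\eps t}}+\frac{\delta^2}{\eps}\Big).
\end{equation}
\item For $t\ge\hat t\coloneqq c_1\eps/\delta^2$, there is a decomposition $\px w=\sum_{i=1}^nv_i\tilde r_i$ such that
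\begin{gather}
\label{eq:waves}
\pt v_i+\px(\tilde\lambda_iv_i)-\eps\,\px^2v_i=\phi_i,\\
\label{eq:sources}
|\tilde r_i-e_i|+|\tilde\lambda_i-\lambda_i|\le C\delta,\qquad \int_{\hat t}^{\infty}\!\int_\R|\phi_i|\dd x\dd t\le C\delta^2.
\end{gather}
\item For two such data, $\norm{S^\eps_tw_0-S^\eps_tw_0'}_{L^1}\le C\norm{w_0-w_0'}_{L^1}$. As $\eps\to0$, $S^\eps_tw_0$ converges in $L^1_{\rm loc}$ to the vanishing viscosity solution $S^0_tw_0$.
\end{enumerate}
\end{theorem}

Items (a) and (c) are contained in Theorem~1, Proposition~2.1, and Corollary~2.2 of \cite{BB}. Item (b) consists of the gradient decomposition of \cite[Sections~5--6]{BB} and of the quadratic bound on the source terms that closes the BV estimate in \cite[Section~10]{BB}. The estimates are written there for $\eps=1$. The general case follows by rescaling $t$ and $x$ by $\eps$, which changes neither the total variation nor the integral in \eqref{eq:sources}. Note that $\delta$ is only an upper bound for $\TV(w_0;\R)$, so we are free to increase it up to $\delta_1$. We decrease $\delta_1$, if necessary, so that
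\begin{equation}
\label{eq:comparable}
|\tilde\lambda_i-\lambda_i|\le2c,\qquad C^{-1}|\px w|\le\sum_{i=1}^n|v_i|\le C|\px w|.
\end{equation}

We pass from $I$ to $\R$ by means of the linear operator
\[
(Eu)(x)\coloneqq
\begin{cases}
(1+x)\,u(-x),&-1<x<0,\\
u(x),&0<x<1,\\
(2-x)\,u(2-x),&1<x<2,\\
0,&x\notin(-1,2).
\end{cases}
\]
It is bounded on $L^1$ and on $L^2$, it maps $H^1(I)$ continuously into $H^1_0(-1,2)$, and it satisfies $\TV(Eu;\R)\le3\bv u$.

\subsection{The control problem}
\label{ssec:def}

\begin{definition}[Controlled solution]
\label{def:controlled}
A function $u$ with values in a compact subset of $\Omega$ is a \emph{controlled solution} on $[0,T]$ with datum $u_0$ if the following conditions hold.
\begin{enumerate}
\item $u\in C^0([0,T];L^1(I))\cap L^2(0,T;H^1(I))$ and $\sup_t\bv{u(t)}<\infty$.
\item $u$ satisfies \eqref{eq:viscous} in the sense of distributions on $(0,T)\times I$.
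\item $u(0)=u_0$.
\end{enumerate}
Its \emph{controls} are the traces $g_0\coloneqq u(\cdot,0)$ and $g_1\coloneqq u(\cdot,1)$.
\end{definition}

The controls are bounded by $\sup_t\bv{u(t)}$. Together with the datum, they determine the solution. Indeed, if $u$ and $\tilde u$ have the same datum and the same controls, then $z=u-\tilde u$ belongs to $L^2(0,T;H^1_0(I))$. Testing its equation with $z$ and using $\norm z_{L^\infty}\le\norm{\px z}_{L^2}$, we get
\[
\ddt\norm z_{L^2}^2\le M\big(1+\norm{\px\tilde u}_{L^2}^2\big)\norm z_{L^2}^2
\]
for some $M<\infty$, whence $z=0$.

Controlled solutions can be concatenated in time. For $\bv{u_0}\le\delta_1/3$, the restriction of $S^\eps_tEu_0$ to $I$ is a controlled solution, because \eqref{eq:BB-bounds} makes $\norm{\px w(t)}_{L^2}^2$ integrable near $t=0$.

\begin{definition}[Feedback solution]
\label{def:feedback}
Fix the sampling period
\begin{equation}
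\label{eq:T0}
T_0\coloneqq\max\Big\{3+\frac{4+\lambda^*}{c},\ \frac1{c^2}\Big\}.
\end{equation}
For $\eps\ge0$, the \emph{feedback solution} $u^\eps$ is defined by $u^\eps(0)=u_0$ and
\[
u^\eps(t)\coloneqq\big(S^\eps_{t-kT_0}\,Eu^\eps(kT_0)\big)\big|_I,\qquad kT_0\le t\le(k+1)T_0,\quad k=0,1,\dots
\]
\end{definition}

Thus the controls on each period are computed from the state measured at the beginning of that period.

\begin{definition}[Block-triangular system]
\label{def:triangular}
The system is \emph{block-triangular at $0$} if there are linear subspaces $\{0\}=Y_0\subset Y_1\subset\dots\subset Y_m=\R^n$ such that, for $j=1,\dots,m$:
\begin{enumerate}
\item $A(u)Y_j\subset Y_j$ for every $u\in Y_j$ close to $0$;
\item the eigenvalues of the map induced by $\Lambda$ on $Y_j/Y_{j-1}$ all have the same sign.
\end{enumerate}
\end{definition}

\section{Main results: uniform stabilization and exact controllability}
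\label{sec:main}

The first theorem gathers the positive results. It assumes neither genuine nonlinearity nor the existence of an entropy, and the system need not be in conservation form.

\begin{theorem}[Uniform controllability]
\label{th:main}
Assume \eqref{ass:H}. There exist $\delta_0,\nu,C>0$ and $\eps_0\in(0,1)$ such that the following statements hold whenever $0<\eps\le\eps_0$ and $\bv{u_0}\le\delta_0$.
\begin{enumerate}[\upshape(i)]
\item \emph{Uniform stabilization:} The feedback solution is defined for all $t\ge0$ and
\begin{equation}
\label{eq:decay}
\bv{u^\eps(t)}\le C\exp\Big(-\nu t\,\min\big\{e^{\nu t},\eps^{-1}\big\}\Big)\bv{u_0}.
\end{equation}
\item \emph{Exact controllability in logarithmic time:} For $T=C\log(1/\eps)$, there is a controlled solution on $[0,T]$ with datum $u_0$ such that
\begin{equation}
\label{eq:exact}
u(T)=0,\qquad \sup_{0\le t\le T}\bv{u(t)}\le C\bv{u_0}.
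\end{equation}
\item \emph{Exact controllability in bounded time:} If the system is block-triangular at $0$, then \eqref{eq:exact} can be achieved with $T=C$.
\item \emph{Inviscid limit:} For every $t\ge0$, $u^\eps(t)\to u^0(t)$ in $L^1(I)$ as $\eps\to0$, and
\[
\bv{u^0(t)}\le C\exp\big(-\nu te^{\nu t}\big)\bv{u_0}.
\]
\end{enumerate}
\end{theorem}

By (i), a tolerance $\eta$ is reached in time $O(\log\log(1/\eta))$, uniformly for $\eps\le1/\log(1/\eta)$.

\begin{remark}
Item (iii) applies with $m=1$ when all the speeds have the same sign, as in supersonic gas dynamics. If each $Y_j/Y_{j-1}$ is one-dimensional, condition (2) of Definition~\ref{def:triangular} is automatic. This covers all triangular systems, and the $2\times2$ systems in which an integral curve of an eigenvector through $\bar u$ is a straight line, such as the Aw--Rascle model. It also covers the Temple systems: the level sets of their Riemann invariants are affine hyperplanes, and the $Y_j$ are obtained by intersecting them.
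\end{remark}

The target need not be close to the datum. The next statement is written in the original coordinates.

\begin{corollary}[Distant states]
\label{cor:distant}
Let $\mathcal K\subset\Omega$ be compact and connected, and assume \eqref{ass:H} at each of its points. There exist $\delta_0,\eps_0,C>0$ with the following property. For $0<\eps\le\eps_0$, any $u_0\colon I\to\mathcal K$ with $\TV(u_0;I)\le\delta_0$ can be driven to any $\bar u\in\mathcal K$ in time $C\log(1/\eps)$, by a controlled solution with $\sup_t\bv{u(t)}\le C$.
\end{corollary}

The second theorem shows that the time in (ii) cannot be bounded in general. Let $n=2$, $A=Df$, and $\lambda_1<0<\lambda_2$. Suppose that both fields are genuinely nonlinear, with eigenvectors oriented so that $D\lambda_i\cdot r_i>0$, and that
\begin{equation}
\label{ass:BC}
r_1\wedge r_2,\quad r_1\wedge(Dr_1\,r_1),\quad r_2\wedge(Dr_2\,r_2)\quad\text{are nonzero and have the same sign at $\bar u$.}
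\end{equation}
These are the hypotheses of \cite{BC}, and they are stable under small perturbations of $f$. They hold at $(\rho,v)=(1,0)$ for
\[
\pt\rho+\px(\rho v)=0,\qquad \pt v+\px\big(\tfrac12v^2+\rho\big)=0.
\]
There $r_1=(-\sqrt\rho,1)$ and $r_2=(\sqrt\rho,1)$, and the three quantities equal $-2$, $-\frac12$, $-\frac12$.

\begin{theorem}[No uniform control time]
\label{th:negative}
Under these assumptions there is $\delta_*>0$ with the following property. For every $\delta>0$, there exists $u_0$ with $\bv{u_0}\le\delta$ such that, for every $T>0$,
\[
\liminf_{\eps\to0}\ \inf_u\,\norm{u(T)}_{L^1(I)}>0.
\]
The infimum is over all controlled solutions of \eqref{eq:viscous} on $[0,T]$ with datum $u_0$ and $\sup_t\bv{u(t)}\le\delta_*$. In particular, the minimal time in which such solutions can reach $0$ tends to $+\infty$ as $\eps\to0$.
\end{theorem}

\section{Proof of Theorem \ref{th:main}}
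\label{sec:proof}

In Section~\ref{ssec:parabolic} we compare the solution with that of the linearized system. This comparison is effective only when the amplitude is small with respect to $\sqrt\eps$. Larger amplitudes are handled by the weighted functional of Section~\ref{ssec:glimm}.

The two estimates are combined in Section~\ref{ssec:decay} to prove (i) and (iv). Item (ii) is proved in Section~\ref{ssec:exact}, and item (iii) in Section~\ref{ssec:bounded}.

\subsection{Parabolic estimates}
\label{ssec:parabolic}

In this subsection and the next, $0<\eps\le1$, $0<\delta\le\delta_1$, and
\begin{equation}
\label{eq:setting}
w(t)=S^\eps_tw_0,\qquad w_0=0\ \text{outside }[-1,2],\qquad \TV(w_0;\R)\le\delta.
\end{equation}
We write the equation as
\begin{equation}
\label{eq:F}
\pt w+\Lambda\px w-\eps\,\px^2w=F\coloneqq(\Lambda-A(w))\,\px w.
\end{equation}
By \eqref{eq:BB-bounds}, $|F|\le C\delta|\px w|$ and $\norm{F(t)}_{L^1}\le C\delta^2$. Let $G$ be the diagonal matrix with entries
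\[
G_i(t,x)\coloneqq(4\pi\eps t)^{-1/2}\exp\Big(-\frac{(x-\lambda_it)^2}{4\eps t}\Big).
\]
Duhamel's formula gives
\begin{align}
\label{eq:duhamel0}
w(t)&=G(t)*w_0+\int_0^tG(t-s)*F(s)\dd s,\\
\label{eq:duhamel1}
\px w(t)&=G(t)*Dw_0+\int_0^t\px G(t-s)*F(s)\dd s.
\end{align}

The first lemma locates the waves during the initial layer $[0,\hat t\,]$, on which the decomposition \eqref{eq:waves} is not available.

\begin{lemma}
\label{lm:localization}
For every $\gamma\ge0$ and $t>0$,
\[
\int_\R e^{\gamma|x|}|\px w(t,x)|\dd x\le C\delta\exp\Big(2\gamma+(\lambda^*+2\eps\gamma)\gamma t+\frac{C\delta^2t}{\eps}\Big).
\]
\end{lemma}

\begin{proof}
Set $\beta\coloneqq(\lambda^*+2\eps\gamma)\gamma$. The inequality $\gamma|y|\le y^2/(8\eps t)+2\eps\gamma^2t$, applied to $y=x-\lambda_it$, yields
\[
\int_\R e^{\gamma|x|}|G(t,x)|\dd x\le Ce^{\beta t},\qquad \int_\R e^{\gamma|x|}|\px G(t,x)|\dd x\le\frac{Ce^{\beta t}}{\sqrt{\eps t}}.
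\]
For $N\ge1$, the weight $\varrho_N(x)\coloneqq\min\{e^{\gamma|x|},N\}$ satisfies $\varrho_N(x+y)\le e^{\gamma|y|}\varrho_N(x)$. For $\mu>0$, the quantity
\[
Z\coloneqq\sup_{t>0}\,e^{-(\beta+\mu)t}\int_\R\varrho_N|\px w(t)|\dd x
\]
is finite by \eqref{eq:BB-bounds}. From \eqref{eq:duhamel1} we obtain
\[
Z\le C\delta e^{2\gamma}+C\delta Z\int_0^\infty\frac{e^{-\mu s}}{\sqrt{\eps s}}\dd s\le C\delta e^{2\gamma}+\frac{C\delta}{\sqrt{\eps\mu}}\,Z.
\]
We choose $\mu$ to be a large multiple of $\delta^2/\eps$, absorb the last term, and let $N\to\infty$.
\end{proof}

\begin{lemma}
\label{lm:linear}
At time $T_0$,
\begin{align}
\label{eq:L1}
\norm{w(T_0)}_{L^1(I)}&\le C\delta^2+C\delta e^{-1/\eps},\\
\label{eq:TV-linear}
\TV(w(T_0);I)&\le C\delta^2\eps^{-1/2}+C\delta e^{-1/\eps}.
\end{align}
\end{lemma}

\begin{proof}
Let $x\in I$ and $y\in[-1,2]$. Since $cT_0\ge1$, we have $|x-y-\lambda_iT_0|\ge4cT_0-2\ge2cT_0$. The Gaussian tail bound gives
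\[
\int_IG_i(T_0,x-y)\dd x\le2e^{-c^2T_0/\eps}\le2e^{-1/\eps}.
\]
Hence the first terms in \eqref{eq:duhamel0} and \eqref{eq:duhamel1} have norm at most $C\delta e^{-1/\eps}$ in $L^1(I)$. For the integral terms we use $\norm{F(s)}_{L^1}\le C\delta^2$, together with $\norm{G(s)}_{L^1}\le C$ and $\norm{\px G(s)}_{L^1}\le C(\eps s)^{-1/2}$.
\end{proof}

\subsection{The weighted Glimm-type functional}
\label{ssec:glimm}

Let $\Theta(s)\coloneqq(1+e^s)^{-1}$. This function satisfies
\[
0<\Theta(s)\le\min\{1,e^{-s}\},\qquad \Theta'<0,\qquad |\Theta''|\le|\Theta'|.
\]
For $\gamma>0$, we attach to the $i$-th family the weight
\[
\omega_i(t,x)\coloneqq
\begin{cases}
\Theta\big(\gamma\,[\,x-1+c(T_0-t)\,]\big),&\lambda_i>0,\\[2pt]
\Theta\big(\gamma\,[\,-x+c(T_0-t)\,]\big),&\lambda_i<0,
\end{cases}
\]
and, for $t\ge\hat t$, we define
\begin{equation}
\label{eq:V}
V_\gamma(t)\coloneqq\sum_{i=1}^n\int_\R\omega_i(t,x)\,|v_i(t,x)|\dd x.
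\end{equation}

\begin{remark}
Far downstream, $\omega_i$ behaves like a multiple of $e^{-\gamma x}$ for waves moving to the right, and of $e^{\gamma x}$ for waves moving to the left, as in \cite{CDGM}. No quadratic term is added to $V_\gamma$. The interaction potentials of \cite{BB} have already been used to obtain \eqref{eq:sources}, and since $\omega_i\le1$ that estimate can be applied as it stands, however large $\gamma$ is.
\end{remark}

\begin{lemma}
\label{lm:monotone}
If $\eps\gamma\le c$ and $\hat t\le T_0$, then $V_\gamma(T_0)\le V_\gamma(\hat t)+C\delta^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:comparable}, $\tilde\lambda_i$ has the sign of $\lambda_i$ and $|\tilde\lambda_i|\ge2c$. For either sign, with $\Theta'$ evaluated at the argument defining $\omega_i$,
\[
\pt\omega_i+\tilde\lambda_i\,\px\omega_i+\eps\,\px^2\omega_i\le-\gamma\,|\Theta'|\,\big(|\tilde\lambda_i|-c-\eps\gamma\big)\le0.
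\]
Kato's inequality applied to \eqref{eq:waves} gives, in the sense of distributions,
\[
\pt|v_i|+\px\big(\tilde\lambda_i|v_i|\big)-\eps\,\px^2|v_i|\le|\phi_i|.
\]
We test this inequality with $\omega_i$. This is allowed because $\omega_i$ and its derivatives are bounded and $v_i(t)$ is bounded in $L^1$. We obtain
\[
V_\gamma(T_0)-V_\gamma(\hat t)\le\sum_{i=1}^n\int_{\hat t}^{T_0}\!\int_\R\omega_i|\phi_i|\dd x\dd t,
\]
and the right-hand side is at most $C\delta^2$ by \eqref{eq:sources}.
\end{proof}

\begin{corollary}
\label{cor:quadratic}
If $\delta$ and $\eps$ are smaller than suitable constants, then
\begin{equation}
\label{eq:TV-quadratic}
\TV(w(T_0);I)\le C\max\{\delta^2,\eps\}.
\end{equation}
\end{corollary}

\begin{proof}
We may replace $\delta$ by $\max\{\delta,\sqrt{c_1\eps}\}$ in \eqref{eq:setting}. It is therefore enough to prove the bound $C\delta^2$ when $c_1\eps\le\delta^2$, that is, when $\hat t\le1$. Choose
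\[
\gamma\coloneqq\log(1/\delta).
\]
Then $\eps\gamma\le c_1^{-1}\delta^2\log(1/\delta)\le c$ for small $\delta$.

Since $\delta^2\hat t/\eps=c_1$, Lemma~\ref{lm:localization} gives
\[
\int_\R e^{\gamma|x|}|\px w(\hat t,x)|\dd x\le C\delta\,e^{\gamma(2+\lambda^*+2c)}.
\]
On the other hand, $\omega_i(\hat t,x)\le e^{\gamma(|x|+1-c(T_0-1))}$, and $c(T_0-1)\ge4+\lambda^*+2c$ by \eqref{eq:T0}. Using \eqref{eq:comparable}, we find
\[
V_\gamma(\hat t)\le C\delta e^{-\gamma}=C\delta^2.
\]
Finally, $\omega_i(T_0,\cdot)\ge\frac12$ on $I$. Hence $\TV(w(T_0);I)\le CV_\gamma(T_0)\le C\delta^2$ by Lemma~\ref{lm:monotone}.
\end{proof}

\subsection{Decay of the feedback solution}
\label{ssec:decay}

\begin{proposition}
\label{prop:step}
There exist $\delta_0\in(0,e^{-1}]$ and $\eps_0>0$ such that, if $\delta\coloneqq\bv{u_0}\le\delta_0$ and $0<\eps\le\eps_0$, then
\[
\sup_{0\le t\le T_0}\bv{u^\eps(t)}\le C\delta,\qquad \bv{u^\eps(T_0)}\le\max\big\{\delta^{5/4},\ \delta e^{-1/(2\eps)}\big\}.
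\]
\end{proposition}

\begin{proof}
The function $w_0=Eu_0$ satisfies \eqref{eq:setting} with $3\delta$ in place of $\delta$, so the first bound follows from \eqref{eq:BB-bounds}.

For the second one, we claim that
\begin{equation}
\label{eq:four-thirds}
\TV(u^\eps(T_0);I)\le C\delta^{4/3}+C\delta e^{-1/\eps}.
\end{equation}
If $\delta^2\ge\eps$, this follows from \eqref{eq:TV-quadratic}. If $\delta^2<\eps$, we take the better of \eqref{eq:TV-linear} and \eqref{eq:TV-quadratic}, and observe that
\[
\min\big\{\eps,\ \delta^2\eps^{-1/2}\big\}\le\eps^{1/3}\big(\delta^2\eps^{-1/2}\big)^{2/3}=\delta^{4/3}.
\]
Since $\norm u_{L^\infty(I)}\le\norm u_{L^1(I)}+\TV(u;I)$, estimate \eqref{eq:L1} shows that \eqref{eq:four-thirds} holds for the full BV norm as well. It remains to choose $\delta_0$ and $\eps_0$ so that $C\delta_0^{1/12}\le\frac12$ and $Ce^{-1/(2\eps_0)}\le\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}\,{\upshape(i)}]
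By Proposition~\ref{prop:step}, the numbers $\bv{u^\eps(kT_0)}$ do not increase, so the feedback solution is global. If one of them is zero, the solution vanishes from then on. Otherwise set $y_k\coloneqq-\log\bv{u^\eps(kT_0)}$. Then $y_0\ge1$ and
\[
y_{k+1}-y_k\ge\tfrac14\min\{y_k,\ 2/\eps\}.
\]
By induction, $y_k\ge\min\{(5/4)^k,2/\eps\}$. Summing the last $\lfloor k/2\rfloor$ increments, we get
\[
y_k-y_0\ge\tfrac14\lfloor k/2\rfloor\,\min\big\{(5/4)^{k/2},\ 2/\eps\big\}.
\]
Let $kT_0\le t\le(k+1)T_0$ with $k\ge2$. Then $\lfloor k/2\rfloor\ge t/(4T_0)$ and $k/2\ge t/(3T_0)$. With $\nu\coloneqq1/(16T_0)$, it follows that
\[
y_k-y_0\ge\nu t\,\min\{e^{\nu t},\eps^{-1}\}.
\]
Since $\bv{u^\eps(t)}\le Ce^{-y_k}$, this proves \eqref{eq:decay} for $t\ge2T_0$. For $t\le2T_0$ it suffices to enlarge $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}\,{\upshape(iv)}]
Suppose that $u^\eps(kT_0)\to u^0(kT_0)$ in $L^1(I)$, which is true for $k=0$. By lower semicontinuity, $\bv{u^0(kT_0)}\le\delta_0$. For $0\le s\le T_0$, Theorem~\ref{th:BB}\,(c) gives
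\[
\norm{(u^\eps-u^0)(kT_0+s)}_{L^1(I)}\le C\norm{(u^\eps-u^0)(kT_0)}_{L^1(I)}+\norm{(S^\eps_s-S^0_s)Eu^0(kT_0)}_{L^1(I)},
\]
and the right-hand side tends to $0$. The convergence follows by induction on $k$. The decay estimate follows from \eqref{eq:decay}, again by lower semicontinuity.
\end{proof}

\subsection{Exact controllability}
\label{ssec:exact}

We need a local controllability result with an explicit dependence on $\eps$. Set $J\coloneqq(-1,2)$. We use the following classical property of the heat equation \cite{FI,FZ}. For $0<s_*\le1$ and $y_0\in L^2(J)$, there is $h\in L^2((0,s_*)\times J)$, vanishing for $x<1$, such that
\begin{equation}
\label{eq:heat-cost}
\norm h_{L^2}\le e^{C/s_*}\norm{y_0}_{L^2}
\end{equation}
and such that the solution of $\partial_sy-\px^2y=h$, $y|_{\partial J}=0$, $y(0)=y_0$ satisfies $y(s_*)=0$.

\begin{lemma}
\label{lm:newton}
There is $K_0>0$ with the following property. Let $0<\eps,\tau\le1$, $M\coloneqq e^{K_0/(\eps\tau)}$, and $u_*\in H^1_0(J)$, and assume that $\norm{u_*}_{H^1}\le d\le1/M$. Then there is $u\in X\coloneqq C^0([0,\tau];H^1_0(J))$ that solves \eqref{eq:viscous} on $(0,\tau)\times I$ and satisfies
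\[
u(0)=u_*,\qquad \norm u_X\le Md,\qquad \norm{u(\tau)}_{H^1}\le Md^2.
\]
\end{lemma}

\begin{proof}
Consider the linear problem
\begin{equation}
\label{eq:linear}
\pt z+\Lambda\px z-\eps\,\px^2z=H\quad\text{on }(0,\tau)\times J,\qquad z|_{\partial J}=0.
\end{equation}
Multiplying by $-\px^2z$ gives $\ddt\norm{\px z}_{L^2}^2\le\frac C\eps\big(\norm{\px z}_{L^2}^2+\norm H_{L^2}^2\big)$. Hence
\begin{equation}
\label{eq:H1}
\norm z_X\le e^{C/\eps}\big(\norm{z(0)}_{H^1}+\norm H_{L^2((0,\tau)\times J)}\big).
\end{equation}
The substitution
\[
z_i(t,x)=\exp\Big(\frac{\lambda_ix}{2\eps}-\frac{\lambda_i^2t}{4\eps}\Big)\,y_i(\eps t,x)
\]
turns each component of \eqref{eq:linear} into a heat equation on the time interval $(0,\eps\tau)$. The exponential factor lies between $e^{-C/\eps}$ and $e^{C/\eps}$. By \eqref{eq:heat-cost} and \eqref{eq:H1}, there is a solution $z$ of \eqref{eq:linear}, with $H=0$ for $x<1$, such that
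\[
z(0)=u_*,\qquad z(\tau)=0,\qquad \norm z_X\le Rd,\qquad R\coloneqq e^{C/(\eps\tau)}.
\]

We look for $u=z+\zeta$. Let $\mathcal T\zeta$ be the solution of \eqref{eq:linear} with zero initial datum and right-hand side $(\Lambda-A(z+\zeta))\,\px(z+\zeta)$. We use \eqref{eq:H1} and the embedding $H^1\subset L^\infty$, and we enlarge the constant in $R$. As long as $z+\zeta$ and $z+\zeta'$ have norm at most $1/R$ in $X$, we obtain
\[
\norm{\mathcal T\zeta}_X\le R\norm{z+\zeta}_X^2,\qquad
\norm{\mathcal T\zeta-\mathcal T\zeta'}_X\le R\big(\norm{z+\zeta}_X+\norm{z+\zeta'}_X\big)\norm{\zeta-\zeta'}_X.
\]
Choose $K_0$ so that $M\ge8R^3$. Then $4R^2d\le\frac12$, and $\mathcal T$ is a contraction of the ball $\norm\zeta_X\le Rd$. Its fixed point satisfies $\norm\zeta_X\le4R^3d^2$. Since $u(\tau)=\zeta(\tau)$, the function $u$ has the required properties.
\end{proof}

\begin{proposition}
\label{prop:local}
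There is $K>0$ such that, if $0<\eps\le1$ and $\bv{u_0}\le e^{-K/\eps}$, there is a controlled solution on $[0,2]$ with datum $u_0$ such that
\[
u(2)=0,\qquad \sup_{0\le t\le2}\bv{u(t)}\le e^{K/\eps}\bv{u_0}.
\]
\end{proposition}

\begin{proof}
On $[0,1]$ we take the restriction of $S^\eps_tEu_0$. By \eqref{eq:BB-bounds}, its BV norm is at most $C\bv{u_0}$, and
\[
d_0\coloneqq\norm{Eu(1)}_{H^1(J)}\le C\eps^{-1}\bv{u_0}.
\]
We split $[1,2)$ into consecutive intervals of lengths $\tau_k=\frac13(\frac23)^k$, $k\ge0$. The corresponding constants $M_k=e^{K_0/(\eps\tau_k)}$ satisfy $M_{k+1}^2=M_k^3$. If $K$ is large, then $\theta\coloneqq M_0^2d_0\le1$.

Starting from $Eu(1)$, we apply Lemma~\ref{lm:newton} on each interval in turn. Suppose that the $H^1(J)$ norm at the beginning of the $k$-th interval is at most $\theta M_k^{-2}$, which is true for $k=0$. Then the lemma applies, and the norm stays below $\theta/M_k$ on that interval. At its end, the norm is at most
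\[
M_k\,\theta^2M_k^{-4}\le\theta M_{k+1}^{-2}.
\]
Therefore the construction continues for all $k$. The $H^1$ norm stays below $M_0d_0$ and tends to $0$ as $t\to2$. Increasing $K$ once more gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}\,{\upshape(ii)}]
We follow the feedback solution up to $t_*\coloneqq\nu^{-1}\log(1/\eps)$. If $\eps_0$ is small enough, \eqref{eq:decay} gives
\[
\bv{u^\eps(t_*)}\le Ce^{-\log(1/\eps)/\eps}\bv{u_0}\le e^{-K/\eps}\bv{u_0}.
\]
Proposition~\ref{prop:local} then leads to $0$ at time $t_*+2\le C\log(1/\eps)$, and during this last stage the BV norm does not exceed $\bv{u_0}$. We extend the solution by $0$ afterwards.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:distant}]
The constants of Theorem~\ref{th:BB} are uniform when the base state varies in a compact set \cite{BB}. The other constants above depend only on $c$, on $\lambda^*$, on the matrix that diagonalizes $A(\bar u)$, and on local bounds for $A$ and its derivatives. Hence Theorem~\ref{th:main}\,(ii) holds with the same constants at all points of $\mathcal K$.

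We first drive $u_0$ to one of its values. Since $\mathcal K$ is compact and connected, this value can be joined to $\bar u$ by a chain of points of $\mathcal K$ at consecutive distances at most $\delta_0$, and the length of the chain is bounded in terms of $\mathcal K$ and $\delta_0$. We apply Theorem~\ref{th:main}\,(ii) to each link.
\end{proof}

\subsection{Block-triangular systems}
\label{ssec:bounded}

For these systems we can use the exponent $\gamma=c/\eps$, one block at a time. Each $Y_j$ is invariant under $\Lambda$, whose eigenvalues are simple, so it is spanned by vectors of the canonical basis. Let $\Pi_j$ be the coordinate projection with kernel $Y_j$. Thus $\Pi_m=0$ and $\Pi_0=\mathrm{Id}$.

\begin{lemma}
\label{lm:block}
Let the system be block-triangular at $0$. If $\delta\coloneqq\bv{u_0}$ is small enough and $0<\eps\le1$, then $w(t)=S^\eps_tEu_0$ satisfies, for $j=1,\dots,m$ and $t>0$,
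\[
\norm{\Pi_{j-1}w(t)}_{L^2(I)}\le Ce^{3c/\eps}\Big(e^{-c^2t/\eps}\,\delta+e^{Ct/\eps}\norm{\Pi_ju_0}_{L^2(I)}\Big).
\]
\end{lemma}

\begin{proof}
By condition (1) of Definition~\ref{def:triangular}, the matrix $\Pi_jA(w)(\mathrm{Id}-\Pi_j)$ vanishes when $\Pi_jw=0$. Hence the source in \eqref{eq:F} satisfies
\begin{equation}
\label{eq:F-block}
|\Pi_jF|\le C\delta\,|\px\Pi_jw|+C\,|\px w|\,|\Pi_jw|,\qquad j=0,\dots,m.
\end{equation}
Fix $j$, and put $a\coloneqq\Pi_jw$ and $b\coloneqq(\Pi_{j-1}-\Pi_j)w$. The speeds of the components of $b$ have a common sign. Let $\sigma\in\{-1,1\}$ be the opposite sign, let $\gamma\coloneqq c/\eps$, and define
\[
[z]^2\coloneqq\int_\R e^{2\sigma\gamma x}|z|^2\dd x.
\]
By Lemma~\ref{lm:localization} and \eqref{eq:BB-bounds}, $w(t)$ decays faster than any exponential, and $\px w(t)$ belongs to every exponentially weighted $L^2$ space for $t>0$. We may therefore integrate by parts in \eqref{eq:F}, which gives
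\[
\frac12\ddt[w_i]^2+\eps[\px w_i]^2=(\sigma\gamma\lambda_i+2\eps\gamma^2)[w_i]^2+\int_\R e^{2\sigma\gamma x}w_iF_i\dd x.
\]
The coefficient $\sigma\gamma\lambda_i+2\eps\gamma^2$ is at most $C/\eps$ for every $i$. For the components of $b$ it is at most $-2c^2/\eps$.

Set $g(t)\coloneqq C\norm{\px w(t)}_{L^\infty}+C\delta^2/\eps$. We use \eqref{eq:F-block} with index $j$ for $a$ and with index $j-1$ for $b$. Young's inequality then yields
\begin{align*}
\ddt[a]^2+\eps[\px a]^2&\le\Big(\frac C\eps+g\Big)[a]^2,\\
\ddt[b]^2&\le\Big(-\frac{4c^2}{\eps}+g\Big)[b]^2+\eps[\px a]^2+g\,[a]^2.
\end{align*}
By \eqref{eq:BB-bounds}, for $0\le s\le t$ and small $\delta$,
\[
\int_s^tg\le C\delta\sqrt{\frac{t-s}{\eps}}+\frac{C\delta^2(t-s)}{\eps}\le C+\frac{2c^2(t-s)}{\eps}.
\]
Gronwall's lemma, applied to the first inequality, gives
\[
[a(t)]^2+\int_0^t\big(\eps[\px a]^2+g\,[a]^2\big)\dd s\le Ce^{Ct/\eps}[a(0)]^2.
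\]
Applied to the second one, it then gives
\[
[b(t)]^2\le Ce^{-2c^2t/\eps}[b(0)]^2+Ce^{Ct/\eps}[a(0)]^2.
\]
To conclude, note that $e^{\sigma\gamma x}\ge e^{-\gamma}$ on $I$, that $e^{\sigma\gamma x}\le e^{2\gamma}$ on $[-1,2]$, and that $a(0)=E\,\Pi_ju_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}\,{\upshape(iii)}]
Let $\delta\coloneqq\bv{u_0}$, and let $C_*$ be the constant of Lemma~\ref{lm:block}. Starting from $N_0\coloneqq2K+2$, define, for $j=1,\dots,m$,
\[
t_j\coloneqq1+\frac{N_{j-1}+3c+1}{c^2},\qquad N_j\coloneqq N_{j-1}+3c+1+C_*t_j.
\]
These numbers do not depend on $\eps$.

We run $m$ stages, in the order $j=m,m-1,\dots,1$. In stage $j$, we extend the current state by $E$, apply $S^\eps$ for the time $t_j$, and restrict to $I$. Each stage multiplies the BV norm by at most a constant. Hence, for $\delta_0$ small, the norm stays below $C\delta$ and Lemma~\ref{lm:block} applies at every stage.

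Suppose that $\norm{\Pi_ju}_{L^2(I)}\le\delta e^{-N_j/\eps}$ at the beginning of stage $j$. This is true for $j=m$, since $\Pi_m=0$. At the end of the stage, for $\eps_0$ small,
\[
\norm{\Pi_{j-1}u}_{L^2(I)}\le C\delta e^{-(N_{j-1}+1)/\eps}\le\delta e^{-N_{j-1}/\eps}.
\]
After the last stage we thus have $\norm u_{L^2(I)}\le\delta e^{-(2K+2)/\eps}$. Since $t_1\ge1$, we also have $\norm{\px^2u}_{L^1(I)}\le C\delta/\eps$ by \eqref{eq:BB-bounds}. By interpolation,
\[
\bv u\le C\Big(\norm u_{L^1(I)}+\norm u_{L^1(I)}^{1/2}\norm{\px^2u}_{L^1(I)}^{1/2}\Big)\le C\delta\,\eps^{-1/2}e^{-(K+1)/\eps}\le\delta e^{-K/\eps}.
\]
Proposition~\ref{prop:local} now gives \eqref{eq:exact} with $T=t_1+\dots+t_m+2$.
\end{proof}

This completes the proof of Theorem~\ref{th:main}.

\section{Proof of Theorem \ref{th:negative}}
\label{sec:negative}

We reduce the statement, by compactness, to the following inviscid result.

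\begin{theorem}[Bressan--Coclite {\cite[Theorem 2]{BC}}]
\label{th:BC}
Consider a genuinely nonlinear $2\times2$ system of conservation laws with $\lambda_1<0<\lambda_2$ that satisfies \eqref{ass:BC}. There exist $\delta_*>0$ and data $u_0$ of arbitrarily small BV norm with the following property. If $u$ is an entropy solution on $(0,\infty)\times I$ with datum $u_0$ and $\sup_t\bv{u(t)}\le\delta_*$, then the shocks of $u(t)$ are dense in $I$ for every $t>0$.
\end{theorem}

A strictly hyperbolic $2\times2$ system has a strictly convex entropy $\eta$, with flux $q$, in a neighborhood of any given state. For weak shocks of a genuinely nonlinear system, the corresponding entropy inequality is equivalent to the Lax condition; see \cite[Chapters~8 and~12]{Daf}. We decrease $\delta_*$ so that both facts apply on the ball $|u|\le\delta_*$.

Take $u_0$ as in Theorem~\ref{th:BC}, and suppose that the conclusion of Theorem~\ref{th:negative} fails for some $T>0$. Then there are $\eps_k\to0$ and controlled solutions $u_k$ with datum $u_0$ such that
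\[
\sup_{0\le t\le T}\bv{u_k(t)}\le\delta_*,\qquad \norm{u_k(T)}_{L^1(I)}\to0.
\]
For every $\varphi\in C_c^\infty(I)$, the equation gives
\[
\Big|\ddt\int_I\varphi\,u_k\dd x\Big|=\Big|\int_I\varphi'\,\big(f(u_k)-\eps_k\px u_k\big)\dd x\Big|\le C\norm{\varphi'}_{L^\infty}.
\]
Together with the BV bound, this shows that a subsequence converges in $C^0([0,T];L^1(I))$. The limit $u$ is a weak solution of $\pt u+\px f(u)=0$, and it satisfies
\[
u(0)=u_0,\qquad u(T)=0,\qquad \sup_t\bv{u(t)}\le\delta_*.
\]
By the convexity of $\eta$,
\[
\pt\eta(u_k)+\px q(u_k)\le\eps_k\,\px^2\eta(u_k)
\]
in the sense of distributions, and the right-hand side tends to $0$. Thus $u$ is an entropy solution. Extended by $0$ for $t\ge T$, it contradicts Theorem~\ref{th:BC}.

The last assertion of Theorem~\ref{th:negative} follows, because a controlled solution that reaches $0$ before time $T$ can be kept there until time $T$. \qed

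\end{document}
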